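\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{ThA}{Theorem}
\renewcommand{\theThA}{\Alph{ThA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\I}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\Com}{\operatorname{Com}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\St}{\operatorname{St}}

\title{Tethered subsurfaces and higher finiteness of Torelli groups}
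\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Torelli group of a surface of genus $g$, closed or with one boundary component, has a classifying space with finite $k$-skeleton whenever $g\ge 2(k+1)(k+3)$. The same holds for the Johnson kernel if in addition $g\ge 33$. The proof is a stability argument. We show that one genus stabilization kills the obstruction to having a finite $k$-skeleton, and that an extension of a nilpotent group by the Torelli group acts cocompactly on a highly connected complex of destabilizations.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_{g,r}$ be a compact oriented surface of genus $g$ with $r\le 1$ boundary components, and let $\Ga(S_{g,r})$ be its mapping class group. The \emph{Torelli group} is defined by the exact sequence
$$1\longrightarrow \I(S_{g,r})\longrightarrow \Ga(S_{g,r})\longrightarrow \Sp_{2g}(\Z)\longrightarrow 1 .$$
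A group is of \emph{type $F_k$} if it has a classifying space with finite $k$-skeleton, so that $F_1$ means finitely generated and $F_2$ means finitely presented. The two groups on the right are of type $F_k$ for all $k$. Johnson \cite{Joh83} proved that the Torelli group is of type $F_1$ when $g\ge 3$. Whether it is of type $F_2$ in large genus is an old question \cite[Problem 2.9]{Kir97}, and it is the first case of the problem of finding the largest $k$ for which it is of type $F_k$ \cite[Sec 5]{Far06}. Our main result says that this number tends to infinity with the genus.

\begin{ThA}\label{thmA}
Let $k\ge 1$ and $g\ge 2(k+1)(k+3)$. Then the Torelli groups $\I(S_{g,1})$ and $\I(S_{g,0})$ are of type $F_k$.
\end{ThA}

The closest earlier results concern homology with constant coefficients. Minahan and Putman \cite{MP} showed that $H_2(\I(S_{g,0});\mathbb Q)$ is finite dimensional for $g\ge5$, and Gaifullin \cite{Gai26} showed that $H_k(\I(S_{g,0});\Z)$ is finitely generated for $k\le g-2$. In its range, Theorem~\ref{thmA} is a much stronger statement. For example, it gives finite generation of $H_k(G;M)$ for every finite index subgroup $G$ of the Torelli group and every $G$-module $M$ that is finitely generated over $\Z$. Our proof does not use \cite{MP,Gai26}.

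\begin{remark}
Some bound on the genus is needed, as the homology of $\I(S_{g,0})$ is infinitely generated in degrees $2g-3$ to $3g-5$ \cite{BBM10,Gai18}. We do not expect our quadratic bound to be optimal, and the proof does not produce explicit cell structures.
\end{remark}

\subsection*{The Johnson kernel}
The Johnson kernel is the subgroup generated by Dehn twists along separating curves. It contains the commutator subgroup of the Torelli group. Ershov--He \cite{EH18} and Church--Ershov--Putman \cite{CEP22} proved that in large genus all such subgroups are finitely generated. We extend this to all dimensions.

\begin{ThA}\label{thmB}
Let $k\ge2$ and $g\ge\max\{33,\,2(k+1)(k+3)\}$, and let $\I$ be $\I(S_{g,1})$ or $\I(S_{g,0})$. Every subgroup of $\I$ containing $[\I,\I]$ is of type $F_k$. In particular, so is the Johnson kernel.
\end{ThA}

\subsection*{Stabilization}
Call a homomorphism $G\to G'$ \emph{$k$-small} if the restriction of $BG\to BG'$ to the $k$-skeleton factors up to homotopy through a finite complex. A group is of type $F_k$ exactly when its identity map is $k$-small. We prove Theorem~\ref{thmA} by induction on $k$, and the gain of one dimension comes from the following result.

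\begin{ThA}[Theorem~\ref{thm:small}]\label{thmC}
Let $k\ge 2$ and $m\ge 5(k+1)$. If $\I(S_{m,1})$ is of type $F_{k-1}$, then the stabilization map $\I(S_{m,1})\to\I(S_{m+1,1})$ is $k$-small.
\end{ThA}

The idea is to consider the mapping classes of $S_{m+1,1}$ that fix the image of the obstruction to being of type $F_k$. They include those supported in the new handle, and we show that they include those obtained by pushing one foot of that handle around $S_{m,1}$. The group these generate contains all of $\Ga(S_{m,1})$. The obstruction therefore factors through its coinvariants, which vanish.

\subsection*{Subsurfaces with prescribed homology}
Proofs of Harer stability such as those of \cite{HV17,RWW17,HVW22} rest on an action of $\Ga(S)$ on a highly connected complex of destabilizations which is transitive on simplices. The Torelli group has infinitely many orbits on these complexes, because it preserves the homology classes of the handles being removed. To repair this, we prescribe finitely many coordinates of those classes, by means of a surjection $\mu\colon H_1(S)\to\Z^d$. This defines a complex $\cP(S)$ of tethered genus $h$ subsurfaces, in $r$ colors (Definition~\ref{def:P}).

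\begin{ThA}[Theorem~\ref{thm:conn}]\label{thmD}
The complex $\cP(S_{g,1})$ is $j$-connected if $r\ge j+2$ and $g\ge (j+2)(d+4h)$.
\end{ThA}

The corresponding result for subsurfaces on which $\mu$ vanishes is due to Putman \cite{Put23}, and is an input to the proof. For a suitable $\mu$, the coordinates that we have not prescribed are permuted transitively by a unipotent subgroup $U\subset\Sp_{2g}(\Z)$. Theorems~\ref{thmC} and~\ref{thmD} then show that the preimage of $U$ in the mapping class group is of type $F_k$. We descend from there to the Torelli group by removing the generators of $U$ one at a time.

\begin{remark}
Several ideas are borrowed. The obstruction used in Section~\ref{sec:stab} and the criterion of Lemma~\ref{lem:criterion} are variants of those of Brown \cite{Bro87}. Studying Bieri--Neumann--Strebel--Renz invariants through commuting elements is a standard method, see \cite{MMV98}. It was applied to Torelli groups in dimension one in \cite{EH18,CEP22}. Those papers, following Dimca--Papadima \cite{DP13}, also exploit the action of $\Sp_{2g}(\Z)$ on characters, as we do.
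\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:conn} contains the proof of Theorem~\ref{thmD}. In Section~\ref{sec:push} we use it to prove a relative finiteness result for the Birman exact sequence, from which we deduce Theorem~\ref{thmC} in Section~\ref{sec:stab}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:fin}.

\section{High connectivity of the complex of prescribed subsurfaces}\label{sec:conn}

Unless stated otherwise, surfaces are compact, connected and oriented, with one boundary component. Their homology is integral, with intersection form $\langle\ ,\ \rangle$. We refer to \cite{FM12} for standard facts on mapping class groups. A space is $(-1)$-connected if it is nonempty, and a map is $j$-connected if its homotopy fibers are $(j-1)$-connected.

We will use two standard facts about the homotopy colimit $Z$ of a diagram of spaces $Z_\sigma$, indexed contravariantly by the simplices of a simplicial complex $B$.
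\begin{itemize}
\item[(H1)] If $Z_\sigma$ is $(j-1)$-connected whenever $\dim\sigma\le j$, then every map from a complex of dimension at most $j$ to $B$ lifts to $Z$ up to homotopy.
\item[(H2)] If $B$ is $j$-connected and each $Z_\sigma$ is $(j-\dim\sigma)$-connected, then $Z$ is $j$-connected.
\end{itemize}

Let $S$ have genus $g$, and let $J\subset\partial S$ be a finite union of open intervals that is neither empty nor dense. A \emph{tethered subsurface} of genus $h$ is an orientation preserving embedding $v\colon S_{h,1}\to S$ together with an arc in its complement, going from a fixed point of $\partial S_{h,1}$ to $J$. It is taken up to isotopy, with the end of the arc allowed to slide in $J$. The tethered subsurfaces are the vertices of a complex $\cT_h(S,J)$, whose simplices are the collections that can be realized disjointly.

Removing a neighborhood of a simplex $\sigma$ leaves a surface $S\setminus\sigma$ of genus $g-h|\sigma|$, whose boundary contains what is left of $J$. The link of $\sigma$ is the corresponding complex for $S\setminus\sigma$. The stabilizer of $\sigma$ in $\Ga(S)$ fixes its vertices and equals $\Ga(S\setminus\sigma)$.

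For a homomorphism $\mu\colon H_1(S)\to\Z^d$, let $\cV_h(S,J,\mu)\subset\cT_h(S,J)$ be the full subcomplex on the vertices $v$ with $\mu\circ v_*=0$.

\begin{theorem}[{\cite[Thm E]{Put23}}]\label{thm:putman}
The complex $\cV_h(S,J,\mu)$ is $j$-connected if $g\ge (j+2)(d+h+1)-1$.
\end{theorem}

\begin{definition}\label{def:P}
Suppose that $\mu$ is surjective. Fix a set of $r\le\infty$ \emph{colors}, and for each color $i$ a homomorphism $\tau_i\colon H_1(S_{h,1})\to\Z^d$. A simplex of $\cP(S)$ is a simplex $\sigma$ of $\cT_h(S,J)$ with its vertices labeled by distinct colors, such that
\begin{enumerate}
\item[(a)] $\mu\circ v_*=\tau_i$ if $v$ has color $i$, and
\item[(b)] $\mu$ is surjective on $H_1(S\setminus\sigma)$.
\end{enumerate}
\end{definition}

The link of $\sigma$ is the complex $\cP(S\setminus\sigma)$ formed with the remaining colors.

\begin{theorem}\label{thm:conn}
The complex $\cP(S)$ is $j$-connected if $r\ge j+2$ and $g\ge (j+2)(d+4h)$.
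\end{theorem}

We will move spheres in $\cP(S)$ off subsurfaces on which $\mu$ vanishes, and then push the handles of such a subsurface around until they provide a cone point. The first lemma says that pushing does not change homotopy classes.

Let $W$ be a surface with data as in Definition~\ref{def:P}, and let $p$ be an interior point close to $\partial W\setminus \overline J$. Define $\cP^\bullet(W)$ like $\cP(W)$, but with all embeddings and isotopies avoiding $p$. Forgetting $p$ gives a map $\cP^\bullet(W)\to\cP(W)$. This map is invariant under the point pushing action of $\pi_1(W,p)$, and it has a section since $p$ is close to the boundary.

\begin{lemma}\label{lem:puncture}
If the link of every vertex of $\cP(W)$ is $(j-1)$-connected, then $\cP^\bullet(W)\to\cP(W)$ is $(j+1)$-connected.
\end{lemma}

\begin{proof}
By the Birman exact sequence, the simplices above $\sigma$ correspond to the cosets of $\pi_1(W\setminus\sigma)$ in $\pi_1(W)$, that is, to the lifts of $W\setminus\sigma$ to the universal cover $\widetilde W$.

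A vertex $v$ determines $2h$ disjoint arcs with ends in $J$, which follow the tether and then the standard loops of $S_{h,1}$. Cutting $W$ along the arcs of all vertices of $\sigma$ gives $W\setminus\sigma$. Let $T_\sigma$ be the tree dual to the lifts of these arcs to $\widetilde W$. Its vertices are the simplices of $\cP^\bullet(W)$ above $\sigma$. For $\sigma'\subset\sigma$ there is a map $T_\sigma\to T_{\sigma'}$, which collapses the edges coming from vertices not in $\sigma'$. Gluing the spaces $\sigma\times T_\sigma$ along these maps gives a space $E$ containing $\cP^\bullet(W)$, and $E\to\cP(W)$ is a homotopy equivalence because trees are contractible.

The space $E$ is obtained from $\cP^\bullet(W)$ by attaching, for each vertex $v$ and each lift of one of its arcs, a copy of $\St(v)\times[0,1]$ along
$$\St(v)\times\{0,1\}\ \cup\ \Lk(v)\times[0,1].$$
This subspace is a suspension of $\Lk(v)$, so it is $j$-connected. Hence the pair $(E,\cP^\bullet(W))$ is $(j+1)$-connected.
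\end{proof}

The point $p$ will stand for one foot of a handle. Suppose that $S$ is a boundary connected sum of $W$ and some one-holed tori, and let $e,f$ be curves meeting once in one of the tori. Let $W^e\subset S$ be obtained by joining $W$ to an annular neighborhood of $e$ by a band that avoids $f$ and the other tori. Then $W^e$ is a copy of $W$ with a hole at $p$, bounded by $e$. Pushing the hole along a loop $\gamma$ of $W$ gives an element $t\in\Ga(W^e)\subset\Ga(S)$, defined up to powers of the Dehn twist $T_e$. It fixes the other tori, and in homology it satisfies
\begin{equation}\label{eq:push}
t(e)=e,\qquad t(f)\in f\pm[\gamma]+\Z e,\qquad t(w)\in w+\Z e\quad\text{for } w\in H_1(W).
\end{equation}

Fix an open interval $J'\subset\partial S$ disjoint from $J$.

\begin{lemma}\label{lem:null}
Let $\nu$ be a vertex of $\cV_{2h}(S,J',\mu)$ and put $W=S\setminus\nu$. Suppose that $r\ge1$ and that the link of every vertex of $\cP(W)$ is $(j-1)$-connected. Then $\cP(S)$ is nonempty, and the inclusion $\cP(W)\to\cP(S)$ is nullhomotopic on the $j$-skeleton.
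\end{lemma}

\begin{proof}
Note that $\mu$ is surjective on $H_1(W)$. Let $\cP'\subset\cP(W)$ consist of the simplices that do not use the color $1$. The complex $\cP(W)$ is obtained from $\cP'$ by coning off the links of the vertices of color $1$, so its $j$-skeleton deforms into the $j$-skeleton $Y$ of $\cP'$. It is enough to contract $Y$ in $\cP(S)$.

Decompose $\nu$ into $2h$ tori, with curves $e_i,f_i$ such that $\langle e_i,f_i\rangle=1$. Since $\mu(e_1)=0$, the inclusion $W^{e_1}\subset S$ induces a map $\cP^\bullet(W)\to\cP(S)$ extending the inclusion of $\cP(W)$. Let $t_1$ push $e_1$ along a loop $\gamma_1$. The inclusion $Y\to\cP^\bullet(W)$ and its composite with $t_1$ have the same projection to $\cP(W)$, so they are homotopic by Lemma~\ref{lem:puncture}. Thus $Y$ can be homotoped to $t_1Y$ in $\cP(S)$. By \eqref{eq:push} we have $\mu\circ t_1=\mu$ on $H_1(W)$, and we can give $\mu(t_1f_1)$ any value by choosing $\gamma_1$.

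Repeat this with $t_1W$ and the second torus, and so on. We obtain $t\in\Ga(S)$ such that $Y$ can be homotoped to $tY$, all $\mu(te_i)$ vanish, and the $\mu(tf_i)$ have any values we like. The classes
$$a_i=t(f_{2i-1}),\qquad b_i=t(f_{2i}-e_{2i-1})\qquad(1\le i\le h)$$
are the standard symplectic basis of a genus $h$ subsurface $v\subset t\nu$, and we may arrange that $\mu\circ v_*=\tau_1$. Tether $v$ by following the tether of $t\nu$ and then the boundary of $S$ up to the nearest interval of $J$. With color $1$, this is a vertex of $\cP(S)$. For $\sigma\in Y$, the complement of $t\sigma\cup v$ carries the homology of $t(W\setminus\sigma)$, so condition (b) holds. Hence $tY$ lies in the star of $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
We argue by induction on $j\ge-1$. The complex $\cV=\cV_{2h}(S,J',\mu)$ is $j$-connected by Theorem~\ref{thm:putman}, so the case $j=-1$ follows from Lemma~\ref{lem:null}.

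Let $j\ge0$, and let $Z\subset\cP(S)\times\cV$ be the union of the cells $\sigma\times\nu$ such that $\sigma$ and $\nu$ can be realized disjointly. The fiber of $Z$ over $\sigma$ is $\cV_{2h}(S\setminus\sigma,J',\mu)$. When $\dim\sigma\le j$ it is $(j-1)$-connected, because $g-h(j+1)\ge(j+1)(d+2h+1)$. By (H1), every sphere of dimension at most $j$ in $\cP(S)$ lifts to $Z$.

The fiber of $Z$ over a $q$-simplex $\nu$ is $\cP(S\setminus\nu)$. For $q\ge1$ it is $(j-q)$-connected by induction, because $2h(q+1)\le q(d+4h)$. For $q=0$, the links of its vertices involve $r-1$ colors and a surface of genus $g-3h$, so they are $(j-1)$-connected by induction. Let $Z^+$ be obtained from $Z$ by coning off the $j$-skeleton of the fiber over each vertex of $\cV$. By Lemma~\ref{lem:null}, the map $Z\to\cP(S)$ extends to $Z^+$. By (H2), the space $Z^+$ is $j$-connected. So the sphere is nullhomotopic.
\end{proof}

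\section{Finiteness in the Birman exact sequence}\label{sec:push}

Let $W$ be a surface, with an interior point $p$ close to its boundary, and write $\pi=\pi_1(W,p)$ and $K=\I(W)$. The subgroup of $\Ga(W,p)$ acting trivially on $H_1(W)$ is $\La=\pi\rtimes K$. Abelianizing $\pi$ gives a $\Ga(W)$-equivariant surjection
$$\theta\colon\La\longrightarrow H_1(W),\qquad\text{with kernel}\quad N=[\pi,\pi]\rtimes K.$$
If $e$ is a small loop around $p$, then $\lambda\in\La$ acts on $H_1(W\setminus p)=H_1(W)\oplus\Z e$ by
\begin{equation}\label{eq:theta}
w\longmapsto w+\langle\theta(\lambda),w\rangle\, e
\end{equation}
for a suitable orientation of $e$, as one checks on $\pi$ and on $K$. Although $[\pi,\pi]$ is free of infinite rank, we show in this section that $N$ is ``finite relative to $K$'' in a range of dimensions.

\subsection{Bieri--Neumann--Strebel--Renz invariants}

Let $G$ be a group of type $F_k$. Nonzero characters $\chi\colon G\to\R$, up to positive scaling, form a sphere. A character extends to an equivariant height function on the universal cover of a finite $k$-skeleton of $BG$. By definition $\chi\in\Sigma^k(G)$ if, for some $C$, the inclusion of $\{\chi\ge0\}$ into $\{\chi\ge -C\}$ is trivial on $\pi_i$ for all $i<k$. We write $\Nov_\chi$ for the Novikov ring of formal sums $\sum n_\gamma \gamma$ having only finitely many terms below each height. We need the following results.

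\begin{itemize}
\item[($\Sigma$1)] \cite{BR88,Ren88} The set $\Sigma^k(G)$ is open. A subgroup containing $[G,G]$ is of type $F_k$ if and only if all nonzero characters vanishing on it lie in $\Sigma^k(G)$.
\item[($\Sigma$2)] \cite{BR88,FGS10} Let $Y$ be a finite connected complex with fundamental group $G$. The set of $\chi$ such that $H_i(Y;\Nov_\chi)=0$ for all $i\le k$ is open. If it contains all nonzero characters vanishing on a subgroup $G'\supset[G,G]$, then $C_*(\widetilde Y)$ is chain equivalent over $\Z G'$ to a projective complex that is finitely generated in degrees at most $k$.
\end{itemize}
If $G'$ in ($\Sigma$2) is also finitely presented, then $\widetilde Y/G'$ has the homotopy type of a complex with finite $k$-skeleton, by Wall \cite{Wal}.

\subsection{Commuting elements}

Let $G$ be any group and $\chi\colon G\to\Z$ a surjection. A finite complex with a map to $BG$ is called \emph{fibered} if its induced infinite cyclic cover has the homotopy type of a finite complex. A fibered complex is homotopy equivalent to the mapping torus of a finite complex, so its homology with coefficients in $\Nov_{\chi}$ vanishes.

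Let $\Com(G,\chi)$ be the simplicial set of tuples $(u_0,\dots,u_q)$ of pairwise commuting elements with all $\chi(u_i)\ne0$. The group $G$ acts on it by conjugation.

\begin{lemma}\label{lem:fibered}
Suppose that some $(k-1)$-connected $G$-complex maps equivariantly to $\Com(G,\chi)$. Then every map from a finite complex of dimension at most $k$ to $BG$ factors up to homotopy through a fibered complex.
\end{lemma}

\begin{proof}
Say that a space $Z$ over $BG$ has property (P) if every map from a finite complex to $Z$ factors up to homotopy through a fibered complex.

If a subgroup $A\subset G$ has a central element $u$ with $\chi(u)\neq0$, then $D\times BA$ has (P) for any space $D$. Indeed, $u$ extends any map from a finite complex $Y$ to $Y\times S^1$, and the cyclic cover of $Y\times S^1$ is homotopy equivalent to a finite cover of $Y$.

Property (P) passes to homotopy pushouts $Z_1\cup_{Z_0}Z_2$. To see this, factor a given map through a homotopy pushout $Y_1\cup_{Y_0}Y_2$ of finite complexes $Y_i$ over $Z_i$. Factor $Y_0\to Z_0$ through a fibered $Y_0'$, and then $Y_i\cup_{Y_0}Y_0'\to Z_i$ through a fibered $Y_i'$ for $i=1,2$. The homotopy pushout $Y_1'\cup_{Y_0'}Y_2'$ is fibered.

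By hypothesis, the map in the statement lifts to the Borel construction of $\Com(G,\chi)$. By compactness it lands in a subspace built by finitely many attachments of $D^q\times BA$ along $S^{q-1}\times BA$, where $A$ is the centralizer of a tuple $(u_0,\dots,u_q)$. As $u_0$ is central in $A$, this subspace has (P).
\end{proof}

\begin{lemma}\label{lem:live}
Let $W$ have genus at least $5(k+1)$, and let $\mu\colon H_1(W)\to\Z$ be surjective. Then $(\La,\mu\circ\theta)$ satisfies the hypothesis of Lemma~\ref{lem:fibered}.
\end{lemma}

\begin{proof}
Let $a,b$ be the standard curves of $S_{1,1}$. Form $\cP^\bullet(W)$ with $h=d=1$ and infinitely many colors, all with $\tau_i(a)=1$ and $\tau_i(b)=0$. Let $\cU(W)$ be the complex obtained by forgetting the colors. The group $\La$ acts on it, and the link of a simplex $\omega$ is $\cU(W\setminus\omega)$. Every finite subcomplex of $\cU(W)$ lifts to $\cP^\bullet(W)$. So, by Theorem~\ref{thm:conn} and Lemma~\ref{lem:puncture}, $\cU(W)$ is $j$-connected whenever $W$ has genus at least $5(j+2)$.

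For a possibly empty simplex $\omega$, let $\cQ(\omega)$ be the poset of pairs $(\omega',v)$, where $\omega'\supset\omega$ is a possibly empty simplex and $v$ is a vertex of its link. The order is
$$(\omega',v)<(\omega'',v')\quad\text{if}\quad\omega'\cup v\subset\omega''.$$
We claim that $\cQ(\omega)$ is $j$-connected if $W\setminus\omega$ has genus at least $5(j+2)$. The poset is covered by the upward closed subsets $\{(\omega,v)\}\cup\cQ(\omega\cup v)$, one for each vertex $v$ of $\cU(W\setminus\omega)$. Each has a least element, so is contractible. The intersection of the subsets indexed by a set $\sigma$ of $q+1\ge2$ vertices is empty unless $\sigma$ is a simplex. In that case it is $\cQ(\omega\cup\sigma)$, which is $(j-q)$-connected by induction on $j$, since $q+1\le5q$. The claim follows from (H2). In particular $\cQ(\emptyset)$ is $(k-1)$-connected.

Given $(\omega,v)\in\cQ(\emptyset)$, put $c=v(a)$. Join $c$ to $\partial(W\setminus\omega)$ by a standard arc in the torus followed by the tether of $v$, and let $c'$ be the band sum of $c$ and $\partial(W\setminus\omega)$ along this arc. The curves $c$ and $c'$ cobound a subsurface containing $p$. Hence
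$$u(\omega,v)=T_cT_{c'}^{-1}$$
lies in $\La$, and \eqref{eq:theta} gives $\mu\theta(u(\omega,v))=\pm\mu(c)=\pm1$. This element is supported in $W\setminus\omega$, and it commutes with every mapping class supported in $W\setminus(\omega\cup v)$. So comparable pairs give commuting elements, and $u$ defines an equivariant map from the nerve of $\cQ(\emptyset)$ to $\Com(\La,\mu\circ\theta)$.
\end{proof}

\subsection{Relative finiteness}

Realize $B\La\to BK$ as a bundle with fiber $W$, and $BN$ as a cover of $B\La$. For a subcomplex $X\subset BK$, write $X^\La$ and $X^N$ for its preimages in $B\La$ and $BN$. If $X$ is finite, then $X^\La$ has the homotopy type of a finite complex.

\begin{proposition}\label{prop:relative}
Let $k\ge2$, let $W$ have genus at least $5(k+1)$, and suppose that $BK$ has one vertex and finite $(k-1)$-skeleton. Then for every sufficiently large finite subcomplex $X\subset BK$, the space $X^N$ has the homotopy type of a complex with finite $k$-skeleton.
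\end{proposition}

\begin{proof}
We only consider $X$ containing the $(k-1)$-skeleton, and put
$$\La_X=\pi_1(X^\La)=\pi\rtimes\pi_1(X).$$
This is a finitely presented group, equal to $\La$ if $k\ge3$.

Let $\mathbb S$ be the sphere of characters that factor through $\theta$. Any open $\Ga(W)$-invariant subset of $\mathbb S$ containing the rational points is all of $\mathbb S$. Indeed, if $\chi(c)\neq0$ for a simple closed curve $c$, then the rays through $\chi\circ T_c^n$ converge to a ray through $\pm\langle c,-\rangle$.

\smallskip
\emph{Step 1: $\pi_1(X^N)$ is finitely presented for large $X$.}
Let $F$ be the free group on the $1$-cells of $BK$, and put $\La_0=\pi\rtimes F$. We first prove:
\begin{itemize}
\item[($*$)] If the projection $\La_0\to\La$ factors through a finitely presented group $\La'$ with $\chi\in\Sigma^2(\La')$, then $\chi\in\Sigma^2(\La_X)$ for all large $X$.
\end{itemize}
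The group $\La$ is the filtered colimit of the $\La_X$. So for large $X$ the projection $\La_0\to\La_X$ also factors through $\La'$, compatibly with $\chi$. As $\La_X$ is then a quotient of $\La'$, we have $\chi\in\Sigma^1(\La_X)$. Equivariant maps and homotopies between Cayley complexes change heights by bounded amounts. Hence there is a constant $C$ such that every loop at height $\ge0$ in the Cayley complex of $\La_0$ becomes nullhomotopic at height $\ge-C$ in that of $\La_X$.

Present $\La_X$ by adding the relators of $\pi_1(X)$ to the semidirect product presentation of $\La_0$. Consider a loop at height $\ge0$ in its Cayley graph, spelling a word $w$. Let $\bar w$ be obtained by deleting the letters of $\pi$. This word is trivial in $\pi_1(X)$, so it spells a loop that bounds a disk of constant height. The word $w\bar w^{-1}$ represents an element of $\pi\subset\La_0$ that is trivial in $\La_X$, and hence in $\La_0$. So its loop lifts to the Cayley graph of $\La_0$, and is nullhomotopic at height $\ge-C$ in the Cayley complex of $\La_X$. This proves ($*$).

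Consider the set of $\chi\in\mathbb S$ that lie in $\Sigma^2(\La_X)$ for all large $X$. It is open, by ($*$) and ($\Sigma$1). By ($*$), it consists of those $\chi$ for which every homomorphism from a finitely presented group to $\La$ factors through a finitely presented $\La'$ with $\chi\in\Sigma^2(\La')$, so it is $\Ga(W)$-invariant. It also contains the rational points. Indeed, by Lemmas~\ref{lem:fibered} and~\ref{lem:live}, a presentation complex of $\La_0$ maps to $B\La$ through a connected fibered complex. The kernel of $\chi$ on its fundamental group $\La'$ is finitely presented, so $\chi\in\Sigma^2(\La')$.

This set is therefore all of $\mathbb S$. By ($*$) and compactness, $\mathbb S\subset\Sigma^2(\La_X)$ for all large $X$, and Step 1 follows from ($\Sigma$1). This proves the proposition for $k=2$.

\smallskip
\emph{Step 2: the case $k\ge3$.}
For $\chi\in\mathbb S$, put $M_\chi=H_1(\pi;\Nov_\chi)$, where $\Nov_\chi$ is the Novikov ring of $\La$. The group $\pi$ is free, and $H_0(\pi;\Nov_\chi)=0$ since $\chi$ is nonzero on $\pi$. The Serre spectral sequence thus gives
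\begin{equation}\label{eq:serre}
H_i(X^\La;\Nov_\chi)\cong H_{i-1}(X;M_\chi)
\end{equation}
for all $X$, including $X=BK$. Enlarging $X$ adds only cells of dimension at least $k$. So it does not change the groups \eqref{eq:serre} for $i<k$, and it induces a surjection for $i=k$.

Call $\chi$ \emph{good} if $H_i(\La;\Nov_\chi)=0$ for $i\le k$. For good $\chi$ and finite $X$, the group $H_k(X^\La;\Nov_\chi)$ is the lowest possibly nonzero homology of a complex of finitely generated free $\Nov_\chi$-modules, so it is finitely generated. It therefore vanishes for large $X$. Thus $\chi$ is good if and only if \eqref{eq:serre} vanishes for $i\le k$ for some finite $X$, and then it vanishes for all larger $X$.

The set of good characters is open by ($\Sigma$2), and it is clearly $\Ga(W)$-invariant. It contains the rational points: by Lemmas~\ref{lem:fibered} and~\ref{lem:live}, each class in $H_i(\La;\Nov_\chi)$ with $i\le k$ then comes from a fibered complex, so is zero. Hence all $\chi\in\mathbb S$ are good. By compactness, every large $X$ works for all of them at once. Now ($\Sigma$2), Step 1 and Wall's theorem give the result.
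\end{proof}

\section{Stabilization}\label{sec:stab}

Fix $k\ge2$. For a group $G$ and a subcomplex $X\subset BG$ containing the base point, put
$$R(X)=\pi_k(BG,X)\cong\ker\big(\pi_{k-1}(X)\to\pi_{k-1}(BG)\big).$$
If $X$ is finite, each element of $R(X)$ dies in some larger finite subcomplex. Finiteness in dimension $k$ is the question whether they all die in the same one.

\begin{definition}
For homomorphisms $\alpha,\beta\colon G\to G'$, write $\alpha\sim\beta$ if for every finite $X\subset BG$ there is a finite $Z\subset BG'$, containing both images of $X$, such that $\alpha_*=\beta_*\colon R(X)\to R(Z)$.
\end{definition}

A homotopy of maps from a finite complex stays in a finite complex. So this relation does not depend on the models of the classifying spaces or on the based maps realizing $\alpha$ and $\beta$. It is an equivalence relation, and it is preserved by composition on either side.

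\begin{lemma}\label{lem:sections}
Under the hypotheses of Proposition~\ref{prop:relative}, any two sections $\alpha,\beta\colon K\to N$ of the projection satisfy $\alpha\sim\beta$.
\end{lemma}

\begin{proof}
Realize $\alpha$ and $\beta$ by based sections of $BN\to BK$, and let $X\subset BK$ be finite and large. The projection induces an isomorphism $R(X^N)\to R(X)$, so $\alpha_*=\beta_*\colon R(X)\to R(X^N)$. By Proposition~\ref{prop:relative}, there is a $k$-connected map $Y\to X^N$ from a finite complex. On the $k$-skeleton of $X$, both sections lift to $Y$ up to homotopy. The lifts agree on $R(X)$, since $\pi_{k-1}(Y)\cong\pi_{k-1}(X^N)$. Take $Z\subset BN$ finite, containing the images of $X$, of $Y$ and of the two homotopies.
\end{proof}

\begin{theorem}\label{thm:small}
Let $W$ have genus at least $5(k+1)$, and let $S$ be the boundary connected sum of $W$ with a one-holed torus. If $K=\I(W)$ is of type $F_{k-1}$, then the inclusion $i\colon K\to\I(S)$ is $k$-small.
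\end{theorem}

\begin{proof}
Write $\kappa_s$ for conjugation by $s$, and consider the subgroup
$$A=\{s\in\Ga(S)\mid \kappa_s\circ i\sim i\}.$$

\emph{Step 1: $A$ contains $\Ga(W)$.}
Let $e,f$ be curves meeting once in the added torus, and let $W^e$ be as in Section~\ref{sec:conn}. The twist $T_f$ commutes with $K$, so it lies in $A$.

Capping the hole gives a surjection $\Ga(W^e)\to\Ga(W,p)$, whose kernel is central and generated by $T_e$. By \eqref{eq:theta}, a lift of an element of $N$ acts trivially on $H_1(W^e)=e^\perp\subset H_1(S)$. It therefore acts on $H_1(S)$ like a power of $T_e$, and so exactly one lift lies in $\I(S)$. This defines a homomorphism $\iota\colon N\to\I(S)$ that extends $i$ and is equivariant under conjugation by $\Ga(W^e)$.

Let $c$ be a nonseparating curve in $W$, and let $c'\subset W^e$ be a band sum of $c$ and $e$ along an arc that avoids $f$. The element $u=T_{c'}T_c^{-1}$ maps to an element $\gamma\in\pi\subset\Ga(W,p)$. Conjugating $K\subset N$ by $\gamma$ gives another section of $N\to K$. So Lemma~\ref{lem:sections} gives
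$$\kappa_u\circ i=\iota\circ\kappa_\gamma|_K\sim\iota|_K=i,$$
that is, $u\in A$. The curves $f$ and $c'$ meet once, so $T_fT_{c'}T_f=T_{c'}T_fT_{c'}$. Substituting $T_{c'}=uT_c$, and using that $T_c$ commutes with $u$ and $T_f$, we find
$$T_c=(uT_fu)^{-1}\,T_fuT_f\in A.$$
These twists generate $\Ga(W)$. It follows that
\begin{equation}\label{eq:inv}
i\circ\kappa_s\sim i\qquad\text{for all }s\in\Ga(W).
\end{equation}

\smallskip
\emph{Step 2: passing to coinvariants.}
Choose $BK$ with finite $(k-1)$-skeleton, and let $X$ be a finite subcomplex containing that skeleton. For large finite $Z\subset B\I(S)$ we have a map $i_*\colon R(X)\to R(Z)$.

The usual action of $\gamma\in\pi_1(X)$ on $R(X)$ agrees, in a larger finite complex, with the map induced by $\kappa_\gamma$. Since $\pi_1(X)$ is finitely generated, \eqref{eq:inv} shows that $i_*$ is $\pi_1(X)$-invariant for large $Z$. The pair $(BK,X)$ is $(k-1)$-connected, so by the relative Hurewicz theorem $i_*$ then factors through $H_k(BK,X;\Z)$. Let $\psi$ be the composite
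$$H_k(K;\Z)\longrightarrow H_k(BK,X;\Z)\longrightarrow R(Z).$$
It is compatible with enlarging $X$ and $Z$. Applying \eqref{eq:inv} to a finite generating set of $\Ga(W)$, we see that for large $Z$ the map $\psi$ factors through the coinvariants $H_k(K;\Z)_{\Ga(W)}$.

These coinvariants are finitely generated. They are the term $E^2_{0,k}$ of the spectral sequence
$$E^2_{p,q}=H_p\big(\Sp(H_1(W));H_q(K;\Z)\big)\Longrightarrow H_{p+q}(\Ga(W);\Z),$$
in which the abutment and all terms with $q<k$ are finitely generated. The cokernel of $H_k(K;\Z)\to H_k(BK,X;\Z)$ is also finitely generated, as it embeds in $H_{k-1}(X;\Z)$. Hence the image of $i_*$ is a finitely generated group, and it becomes trivial after enlarging $Z$ once more.

Now take $X$ to be the $(k-1)$-skeleton. Triviality of $i_*$ means that the image of each $k$-cell of $BK$ is homotopic into $Z$ relative to its boundary. So the $k$-skeleton of $BK$ maps through $Z$ up to homotopy.
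\end{proof}

\section{Finiteness properties}\label{sec:fin}

\subsection{A criterion}

We first justify the claim that a group $G$ whose identity is $k$-small is of type $F_k$. By induction on $k$ we may take $BG$ with finite $(k-1)$-skeleton. Its $k$-skeleton deforms into a finite subcomplex. Enlarge that subcomplex to contain the track of the $(k-1)$-skeleton under the deformation. Its inclusion into $BG$ is then $k$-connected, which proves the claim.

\begin{lemma}\label{lem:criterion}
Let $G$ act on a $(k-1)$-connected simplicial complex $B$, with each stabilizer fixing its simplex pointwise. Suppose that the stabilizers of simplices of dimension at most $k$ are of type $F_{k-1}$, and that $G_v\to G$ is $k$-small for each vertex $v$. Suppose also that one of the following holds.
\begin{enumerate}
\item[(a)] There are finitely many orbits of simplices.
\item[(b)] The action extends to a group $G'\supset G$ of type $F_k$ that has the same orbits of simplices.
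\end{enumerate}
Then $G$ is of type $F_k$.
\end{lemma}

\begin{proof}
We claim that there is a $G$-subcomplex $B'\subset B$ with finitely many orbits whose Borel construction $B'_{hG}\to BG$ has a section over the $k$-skeleton. In case (a), take $B'=B$. In case (b), choose $BG'$ with finite $k$-skeleton. The bundle $B_{hG'}\to BG'$ has a section over this skeleton. By compactness, the section lands in $B'_{hG'}$ for a subcomplex $B'$ with finitely many $G'$-orbits, and these are also its $G$-orbits. Pull the section back along the covering $BG\to BG'$.

The space $B'_{hG}$ is built from finitely many pieces $D^q\times BG_\sigma$, one for each orbit of $q$-simplices. Those with $q\ge1$ contribute finitely many cells of dimension at most $k$. So, up to homotopy, its $k$-skeleton is obtained by attaching finitely many cells to the $k$-skeleta of finitely many $BG_v$. Each of the latter maps to $BG$ through a finite complex. Pushing out along these maps shows that the $k$-skeleton of $B'_{hG}$ does too. Hence the identity of $G$ is $k$-small.
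\end{proof}

\subsection{The Torelli group}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The kernel of $\I(S_{g,1})\to\I(S_{g,0})$ is the fundamental group of the unit tangent bundle of $S_{g,0}$, which has a finite classifying space. So it is enough to treat $S=S_{g,1}$, see \cite[Sec 7.2]{Geo08}. We use induction on $k$, starting from Johnson's theorem \cite{Joh83} for $k=1$.

Let $k\ge2$ and $g\ge2(k+1)(k+3)$. Then $g-k-1\ge2k(k+2)$ and $g-1\ge5(k+1)$. By induction, $\I(S_{m,1})$ is of type $F_{k-1}$ for $m\ge g-k-1$. By Theorem~\ref{thm:small}, the map $\I(S_{g-1,1})\to\I(S)$ is $k$-small.

Write $H=H_1(S)$, and let $\Ga_Q\subset\Ga(S)$ be the preimage of a subgroup $Q\subset\Sp(H)$. Let $J$ be a single interval, so that the vertices of a simplex of $\cT_1(S,J)$ are ordered by their tethers. We need two facts about the action of $\Ga_Q$ on this complex.

\begin{enumerate}
\item[(i)] \emph{Two simplices that induce the same ordered tuple of maps $H_1(S_{1,1})\to H$ are in the same orbit of $\I(S)$.} Indeed, $\Ga(S)$ is transitive on simplices of each dimension, and $\Ga(S\setminus\sigma)$ surjects onto $\Sp(H_1(S\setminus\sigma))$.

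\item[(ii)] \emph{If $Q$ is finitely generated and nilpotent, the stabilizers in $\Ga_Q$ satisfy the hypotheses of Lemma~\ref{lem:criterion}.} The stabilizer of $\sigma$ has $\I(S\setminus\sigma)$ as a normal subgroup, and the quotient is a subgroup of $Q$, so is of type $F_n$ for all $n$. Hence the stabilizer is of type $F_{k-1}$ when $\dim\sigma\le k$. For a vertex $v$, its classifying space is obtained from $B\I(S\setminus v)$ by attaching cells, only finitely many of which have dimension at most $k$. As $\I(S\setminus v)\to\I(S)\subset\Ga_Q$ is $k$-small, so is the inclusion of the stabilizer.
\end{enumerate}

Put $d=2(k+1)$. Choose an isotropic summand $L\subset H$ with basis $x_1,\dots,x_d$, and let
$$U=\{u\in\Sp(H)\mid u\text{ is the identity on }L\text{ and on }L^\perp/L\}.$$
Sending $u$ to $u-1$ maps $U$ onto $\Hom(L^\perp/L,L)$. The kernel fixes $L^\perp$ pointwise, and is central and free abelian of finite rank. So $U$ is finitely generated and nilpotent.

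\smallskip
\emph{Step 1: $\Ga_U$ is of type $F_k$.}
The surjection $\mu=(\langle x_i,-\rangle)_i\colon H\to\Z^d$ is $U$-invariant. Form $\cP(S)$ with $h=1$ and $k+1$ colors, where $\tau_i$ takes the standard basis of $H_1(S_{1,1})$ to the $(2i-1)$st and $2i$th basis vectors of $\Z^d$. The group $\Ga_U$ acts on $\cP(S)$. Since $g\ge(k+1)(d+4)$, Theorem~\ref{thm:conn} shows that $\cP(S)$ is $(k-1)$-connected. Applied to links, it also shows that every simplex lies in one that uses all the colors.

Such a simplex gives classes $y_1,\dots,y_d\in H$ with $\langle x_i,y_l\rangle=\delta_{il}$, whose mutual intersection numbers do not depend on the simplex. Together with $L$ they span a unimodular sublattice, and its orthogonal complement maps isomorphically to $L^\perp/L$. Any two such tuples therefore differ by an element of $U$. By (i), the $\Ga_U$-orbit of the simplex depends only on the order in which the colors appear along $J$. So there are finitely many orbits, and Step 1 follows from (ii) and Lemma~\ref{lem:criterion}(a).

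\smallskip
\emph{Step 2: descent to $\I(S)$.}
The group $\Hom(L^\perp/L,L)$ has a basis of maps of the form $\langle z,-\rangle x_l$ with $z\in L^\perp$. Let $t_1,\dots,t_n\in U$ consist of lifts of this basis, followed by a basis of the kernel. Put $U_i=\langle t_i,\dots,t_n\rangle$. Then
$$U=U_1\supset U_2\supset\dots\supset U_{n+1}=1,\qquad U_i=U_{i+1}\langle t_i\rangle,$$
and $t_i$ is the identity on $(L+\Z z_i)^\perp$ for some $z_i\in L^\perp$, possibly zero.

Suppose that $\Ga_{U_i}$ is of type $F_k$. Let $\cV=\cV_1(S,J,\mu')$, where $\mu'=(\mu,\langle z_i,-\rangle)$. This is the complex of tethered tori whose homology is orthogonal to $L+\Z z_i$. It is $(k-1)$-connected by Theorem~\ref{thm:putman}, since $g\ge(k+1)(d+3)$. The lattice $L+\Z z_i$ is $U$-invariant, so $\Ga_{U_i}$ acts on $\cV$. The element $t_i$ fixes the homology of every simplex of $\cV$ pointwise. Hence, by (i), the groups $\Ga_{U_i}$ and $\Ga_{U_{i+1}}$ have the same orbits. By (ii) and Lemma~\ref{lem:criterion}(b), $\Ga_{U_{i+1}}$ is of type $F_k$.

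After $n$ steps we conclude that $\Ga_{U_{n+1}}=\I(S)$ is of type $F_k$.
\end{proof}

\subsection{The Johnson kernel}

\begin{proof}[Proof of Theorem~\ref{thmB}]
As before, taking preimages reduces the closed case to that of $\I=\I(S)$ with $S=S_{g,1}$. By Theorem~\ref{thmA} and ($\Sigma$1), we must show that $\Sigma^k(\I)$ contains every nonzero character.

Let $H=H_1(S)$ and $H_\R=H\otimes\R$. By \cite{Joh80,Joh85}, every real character of $\I$ is obtained by pairing the Johnson homomorphism $\I\to\bigwedge^3H$ with a unique $\xi\in\bigwedge^3H_\R$, using the intersection form. We write $\chi_\xi$ for this character, and $\omega\in\bigwedge^2H$ for the symplectic element.

Suppose first that $\xi=\pm x\wedge\omega$ with $x$ primitive, or that $\xi=\pm x\wedge y\wedge w$ with $x,y,w$ a basis of a summand of $H$. In the first case let $\mu=\langle x,-\rangle\colon H\to\Z$. In the second let $\mu\colon H\to\Z^3$ be given by pairing with $x,y,w$. Fix a bounding pair map $\phi\in\I(S_{2,1})$ whose Johnson image is $a_1\wedge b_1\wedge a_2$, in a symplectic basis of $H_1(S_{2,1})$. Choose $\tau$ on $H_1(S_{2,1})$ with $\tau(a_2)=1$ in the first case, and with $\tau(a_1),\tau(b_1),\tau(a_2)$ a basis of $\Z^3$ in the second.

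Form $\cP(S)$ with $h=2$ and $k+1$ colors, all with $\tau_i=\tau$. Our bound implies $g\ge11(k+1)$, so this complex is $(k-1)$-connected by Theorem~\ref{thm:conn}. For each vertex $v$ we have $\chi_\xi(v_*\phi)\ne0$, and disjoint subsurfaces give commuting elements. Ordering vertices by color, we obtain an $\I$-equivariant map $\cP(S)\to\Com(\I,\chi_\xi)$. By Lemma~\ref{lem:fibered}, a finite $k$-skeleton of $B\I$ maps to $B\I$ through a fibered complex. Passing to infinite cyclic covers shows that the identity of $\ker\chi_\xi$ is $k$-small. So $\ker\chi_\xi$ is of type $F_k$, and $\chi_\xi\in\Sigma^k(\I)$ by ($\Sigma$1).

It remains to reduce to these characters. The complement of $\Sigma^k(\I)$ is closed and $\Sp(H)$-invariant. Suppose that it contains $\xi$. The transvection along a primitive $x\in H$ satisfies
$$T_x^n\xi=\xi+n\,x\wedge\iota_x\xi,$$
where $\iota_x$ is contraction with $\langle x,-\rangle$. Letting $n\to\infty$, we may replace $\xi$ by $x\wedge\iota_x\xi$ whenever this is nonzero.

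As $\bigwedge^3H_\R$ has no nonzero invariants, we may thus assume that $\xi=x\wedge\eta$ with $\eta\in\bigwedge^2(x^\perp/x)\otimes\R$. If $\eta$ is fixed by all transvections of $x^\perp/x$, then $\xi$ is a multiple of $x\wedge\omega$. Otherwise a second replacement gives $\xi=x\wedge y\wedge z$, where $x,y$ are a basis of an isotropic summand, and $z\in H_\R$ is orthogonal to both and not in their span. Choose $w\in H$ orthogonal to $x$ and $y$, primitive modulo them, and with $\langle w,z\rangle\ne0$. A third replacement gives a multiple of $x\wedge y\wedge w$. In both cases we have reached a character in $\Sigma^k(\I)$, which is a contradiction.
\end{proof}

\end{document}
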